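# Quasiperiodic patches of the SQG equation with any number of frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\alpha\in[1,2)$, including the SQG exponent $\alpha=1$, and every $\nu\ge2$, we construct linearly stable patch solutions of the generalized SQG equation that are close to the disk and quasiperiodic with $\nu$ independent frequencies. The excited modes range over a set of density one, and the amplitudes over a set of asymptotically full measure. This extends a theorem of Gómez-Serrano, Ionescu and Park, which requires $\alpha>1$ and whose hypotheses were verified for lacunary sets of modes with a large symmetry.

## 1. Introduction

We consider the generalized surface quasi-geostrophic (gSQG) equations
$$\partial_t\Theta+\mathbf v\cdot\nabla\Theta=0,\qquad \mathbf v=-\nabla^\perp(-\Delta)^{-1+\alpha/2}\Theta\qquad\text{in }\mathbb R^2 .$$
They reduce to the Euler equation at $\alpha=0$ and to the SQG equation at $\alpha=1$. A *patch* is a solution that is the indicator function of a moving domain. After multiplying time by a constant, its boundary $z(t,\cdot):\mathbb T\to\mathbb C$ obeys
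$$z_t(x)=\int_{\mathbb T}\frac{z_x(x)-z_x(x-y)}{|z(x)-z(x-y)|^\alpha}\,dy+(\text{a real multiple of }z_x(x)).\tag{1.1}$$
Our aim is to construct large families of global solutions of (1.1) near the disk, for a fixed exponent $\alpha\ge 1$.

### 1.1. Overview of related works

Rigidly rotating patches were constructed by Hassainia–Hmidi [HH] for $\alpha<1$ and by Castro–Córdoba–Gómez-Serrano [CCG] for $1\le\alpha<2$. Berti–Cuccagna–Gancedo–Scrobogna [BCGS] proved an extended lifespan near the disk for $1<\alpha<2$.

Quasiperiodic patches have been obtained by the KAM theory for quasilinear equations developed in [BBM, BBHM]. Berti–Hassainia–Masmoudi [BHM] treated the Euler equation near Kirchhoff ellipses. Hassainia–Hmidi–Masmoudi [HHM] treated gSQG for $\alpha$ in Cantor subsets of $(0,1/2)$.

The closest work is the monograph of Gómez-Serrano–Ionescu–Park [GIP], which treats each fixed $\alpha\in(1,2)$ by using the amplitudes as parameters. Its non-resonance hypotheses are verified when the excited modes are $\mathtt M$ times a lacunary set, with $\mathtt M$ large. Linear stability is proved there for $\mathtt M$-fold symmetric perturbations. In [GIP, §1.3] the authors explain that their reduction breaks down at $\alpha=1$. They also expect that generic sets of modes can be used.

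### 1.2. Main result

Let $\mathtt j=(j_1,\dots,j_\nu)$ be integers with $2\le j_1<\dots<j_\nu$, called the *tangential sites*. We call $\mathtt j$ *admissible* if it satisfies the conditions (H1)–(H3) of Section 3.4.

**Theorem 1.1.** *Let $\alpha\in[1,2)$ and $\nu\ge2$, and let $\mathtt j$ be admissible. For all small $\epsilon>0$ there is a measurable set $\mathcal C_\epsilon\subset[1,2]^\nu$, with $|\mathcal C_\epsilon|\to1$ as $\epsilon\to0$, such that the following holds for each $\zeta\in\mathcal C_\epsilon$.*

1. *There are $\Omega\in\mathbb R^\nu$ with rationally independent components and an even function $\mathsf f\in C^\infty(\mathbb T^\nu)$ such that the curves*
$$x\mapsto\sqrt{1+f(t,x)}\,e^{ix},\qquad f(t,x)=\mathsf f(\Omega t+\mathtt jx),$$
*solve (1.1) for all $t\in\mathbb R$. The function $f$ is real analytic in $(t,x)$. In every $C^r$ norm, uniformly in $\zeta$,*
$$\mathsf f(\varphi)=2\epsilon\sum_i\sqrt{j_i\zeta_i}\cos\varphi_i+o(\epsilon).$$
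2. *The solution is linearly stable under perturbations with no symmetry, in the sense of Proposition 8.1.*

**Theorem 1.2.** *For every $\alpha\in[1,2)$ and $\nu\ge2$, the number of non-admissible $\mathtt j$ with $j_\nu\le J$ is $o(J^\nu)$ as $J\to\infty$.*

**Remark 1.3.** Theorem 1.1 covers the SQG equation for every $\nu$. For $1<\alpha<2$, the two theorems give quasiperiodic solutions for generic sites, as expected in [GIP], and remove the symmetry restriction from the stability statement.

**Remark 1.4.** We do not treat $\alpha<1$, and we do not show that every $\mathtt j$ is admissible. Our hypotheses differ from those of [GIP], and we claim no implication between them. Stability is formulated for the shape of the patch, that is, modulo similarities and a change of time.

### 1.3. Strategy of the proof and the structure of the paper

At $\alpha=1$ the linear frequencies grow like $\xi\log|\xi|$, and the linearized operator contains a transport term $b\,\partial_x$. A wave packet of frequency $\xi$ has speed $v\approx\log|\xi|$. It resonates with the harmonic $e^{il\cdot(\omega t+\mathtt jx)}$ of $b$ when $\omega\cdot l\approx v\,\mathtt j\cdot l$. Since $v$ sweeps a half-line, no exclusion of parameters removes these resonances.

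They occur, however, only when $|\omega\cdot l|\gtrsim\log|\xi|$. If the solution is analytic in time in a wide strip, the resonant harmonics have size $O(|\xi|^{-M})$, and the operator is reducible. This costs a fixed amount of analyticity width, which cannot be paid at every Newton step. We recover the width in three steps.

1. We parametrize the curve so that the quasimodes $e^{i\xi x+u_\xi}$ have phases $u_\xi=O(|\xi|/\log|\xi|)$.
2. For most $\xi$ we construct quasimodes that are accurate on the full strip.
3. The remaining resonant modes occupy a small proportion of the $\xi$ axis and of the $\omega\cdot l$ axis. We flatten the exponential weight there and use the lossy inverse.

The last step is possible because we ask for analyticity only in $t$ and $x$, and for Gevrey regularity in the other directions of $\mathbb T^\nu$. At scale $N$ the inverse then loses a factor $\exp(CN/\log^{7/4}N)$, which corresponds to a summable loss of width.

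We use several known ideas:

- the tangent-angle formulation [HLS] (see [Ga] for constant-speed parametrizations of patches);
- quasiperiodic traveling waves [BFM, FG];
- Newton schemes on the Fourier lattice with exponential weights [CW, Bo];
- Melnikov conditions that lose derivatives [BBHM];
- a triangular form in the tangential directions, in the spirit of [BB].

Changes of variables are kept in the nonlinear equation to preserve analyticity also in [CMP, GZ].

Sections 2 and 3 contain the notation and the equation. Section 4 defines the Newton iteration. Sections 5 and 6 reduce the linearized operator, and Section 7 recovers the width. Theorem 1.1 is proved in Section 8, and Theorem 1.2 in Appendix A.

## 2. Preliminaries and notations

We put $\tau=\nu+1$. We then fix, in this order, a small $\mathsf b>0$, a large $M$ and a large $A$. The constants $C,c$ may depend on $\alpha,\mathtt j,A$, but powers written with exponent $C$ depend only on $\nu$. The constants $C_\gamma$ depend also on a parameter $\gamma\in(0,1)$. The number $\epsilon$ is small in terms of all of these.

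### 2.1. The dispersion relation

Let $\mathsf d(y)=|2\sin(y/2)|$. For $\xi\in\mathbb Z$ put
$$m(\xi)=\int_{\mathbb T}(1-\cos\xi y)\,\mathsf d(y)^{-\alpha}dy,\qquad W(\xi)=\xi\,(m(\xi)-m(1)).$$
For $n\ge0$ one has $m(n+1)-m(n)=c_\alpha\Gamma(n+\frac\alpha2)/\Gamma(n+2-\frac\alpha2)$ with $c_\alpha>0$; see [CCG] or [GIP, §2.4]. Up to an additive constant, $m(\xi)$ therefore equals $\frac{c_\alpha}{\alpha-1}\Gamma(\xi+\frac\alpha2)/\Gamma(\xi+1-\frac\alpha2)$, or $2(\Gamma'/\Gamma)(\xi+\frac12)$ if $\alpha=1$. We extend $m$ holomorphically to $\operatorname{Re}\xi>0$ by this formula, and then evenly. By Stirling's formula,
$$m'(\xi)=c_\alpha\xi^{\alpha-2}\big(1+O(\xi^{-2})\big).\tag{2.1}$$
Let $X$ be real with $|X|$ large, and put $v=W'(X)$. Then $c\log|X|\le v\le|X|^{\alpha/2}$, and $|W|\le Cv|X|$ on the disk $|\xi-X|\le3|X|/4$. Moreover, for real $\xi$,
$$|W(X)-W(\xi)|\ge c|X-\xi|\log|X|.\tag{2.2}$$

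The second difference of $W$ at $n\ge1$ equals $\frac{\alpha n}{n+1-\alpha/2}(m(n)-m(n-1))\ge cn^{\alpha-2}$. Hence, for all integers $a,b$,
$$|W(a+b)-W(a)-W(b)|\ge c\,|ab(a+b)|\,(1+|a|+|b|)^{\alpha-3}.\tag{2.3}$$
By the same strict convexity, four nonzero integers with $\sum\xi_i=\sum W(\xi_i)=0$ cancel in pairs. We refer to these two known facts [BCGS, GIP] as the absence of three- and four-wave resonances.

### 2.2. Function spaces and norms

For $l\in\mathbb Z^\nu$ write $|l|=\sum|l_i|$, $k=k(l)=\mathtt j\cdot l$ and $e_l=e^{il\cdot\varphi}$. The unit vectors of $\mathbb Z^\nu$ are $\mathtt e_i$.

Given $\omega\in\mathbb R^\nu$, a series $g=\sum g_{l,n}e_le^{inx}$ represents a function of $(t,x)$ through $\varphi=\omega t+\mathtt jx$. Thus $D=-i\partial_x$ and $D_t=-i\partial_t$ multiply $e_le^{inx}$ by $k(l)+n$ and $\omega\cdot l$, respectively. We write $\langle g\rangle_x$ for the projection onto $D=0$, and $\Pi$ for the projection onto $|D|\ge2$. The operator $\partial_x^{-1}$ annihilates the mean. Unless we say otherwise, functions depend on $\varphi$ alone.

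We use the subadditive length
$$[l]=A|\omega\cdot l|+|k(l)|+|l|^{1/2}.$$
A *weight* is a function $w(l)=e^{s[l]-\delta'|k|}$ with $0\le\delta'\le s$. It defines the algebra norm $\|g\|_w=\sum|g_{l,n}|w(l)$. If $\delta'=0$ we write $\|g\|_s$ and call $s$ the *width*. The function $\log\|g\|_s$ is convex in $s$.

When $g$ and $\omega$ depend on $\zeta$, we put
$$\|g\|^{(i)}_s=\sum_{|\beta|\le i}\|\partial_\zeta^\beta g\|_s/\beta!,$$
evaluated at one point $\zeta$ with the weight of that point. These are also algebra norms. For scalars we write $|\cdot|^{(i)}$.

### 2.3. Symbols

A *symbol* assigns a function $a(\xi)$ on $\mathbb T^\nu$ to each $\xi\in\mathbb Z$. It acts by $e_le^{inx}\mapsto a(k(l)+n)e_le^{inx}$. The composition $aa'$ has symbol $\sum_la'(\xi)_l\,e_l\,a(\xi+k(l))$, so $\sup_\xi\|a(\xi)\|_w$ is an algebra norm.

Fix a weight $w$ and $\delta\in(0,1]$, and put $w^+=we^{\delta|k|}$. We say that $a\in\Sigma^r$ if $a=\sum_{n\ge0}a_n$, where:

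- $a_n(\xi)$ has only modes with $|k|\le n$;
- $a_n$ extends holomorphically to $|\operatorname{Re}\xi|>n$;
- on $\mathbb Z$ and on these half-planes, $\|a_n(\xi)\|_w\le C\langle n\rangle^Ce^{-\delta n}\langle\xi\rangle^r$.

The constants in this definition will be independent of $w$ and $\delta$. The composition formula gives $\Sigma^r\Sigma^{r'}\subset\Sigma^{r+r'}$. Multiplication by $g$ belongs to $\Sigma^0$ if $\|g\|_{w^+}\le C$, and $m(D)\in\Sigma^{\alpha/2}$.

Suppose that $\|a(\xi)\|_{w^+}\le C\langle\xi\rangle^C$ and $\Pi a=0$. Then $a(\xi)$ has only modes with $|k+\xi|\le1$, so $a$ belongs to every $\Sigma^r$. We call such symbols *negligible*.

### 2.4. A re-expansion lemma

The following lemma takes the place of Egorov's theorem. It needs only Lipschitz dependence of the phases on $\xi$.

**Lemma 2.1.** *Let $d$ be a pseudometric on $\mathbb Z$ with $d(\xi,\xi')\le\eta|\xi-\xi'|$, and let $\|u_\xi-u_{\xi'}\|_{s+2\eta}\le d(\xi,\xi')$. Let $\phi:\mathbb Z^\nu\to\mathbb R$ satisfy $|\phi(l)-\phi(l')|\le s[l-l']$, with $\phi(l)-\eta|k(l)|$ bounded below. Then for each $\xi$ there is a linear map $a\mapsto\tilde a$ such that*
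$$e^{u_\xi}a=\sum_l\tilde a_l\,e^{u_{\xi+k(l)}}e_l,\qquad\sum_l|\tilde a_l|e^{\phi(l)}\le2\sum_l|a_l|e^{\phi(l)+2d(\xi,\xi+k(l))}.$$
*The same holds with one $\zeta$-derivative in all the norms.*

*Proof.* Assign to a term $e^{u_{\xi'}}e_l$ the cost $e^{\phi(l)}y^2$, where $y=e^{d(\xi',\xi'')}$ and $\xi''=\xi+k(l)$. Write
$$e^{u_{\xi'}}e_l=e^{u_{\xi''}}e_l+e^{u_{\xi''}}\big(e^{u_{\xi'}-u_{\xi''}}-1\big)e_l .$$
The first term has the required form. Expand the bracket in Fourier series. The second term becomes a combination of terms whose total cost is at most $e^{\phi(l)}(y-1)\le\frac14e^{\phi(l)}y^2$. Now iterate. The remainders tend to zero, because the cost of a term controls its norm $\|\cdot\|_0$. ∎

## 3. The shape equation

In this section we rewrite (1.1) so that the top order of its linearization has constant coefficients and the transport coefficient has zero spatial mean.

### 3.1. The equation

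For small $\theta=\Pi\theta$ put $\vartheta=x+\theta+\theta^c$. Here $\theta^c=O(\theta^2)$ has spatial frequencies $\pm1$, and the implicit function theorem determines it from the closure conditions $\langle e^{\pm i\vartheta}\rangle_x=0$. Put
$$Z_\pm=\partial_x^{-1}(\pm ie^{\pm i\vartheta}),\qquad \Delta g=g(x)-g(x-y),\qquad|\Delta Z|^2=\Delta Z_+\Delta Z_- .$$
For real $\theta$, the curve $Z_+$ is closed and has unit speed. Define
$$U=\int_{\mathbb T}\frac{\sin\Delta\vartheta}{|\Delta Z|^\alpha}dy,\qquad\mathsf c=\int_{\mathbb T}\Big(\frac{\cos\Delta\vartheta}{|\Delta Z|^\alpha}-\mathsf d^{-\alpha}\Big)dy,\qquad T=\partial_x^{-1}(U\vartheta_x)-\langle\mathsf c\rangle_x-m(1).$$
The *shape equation* is
$$\theta_t=\mathcal X(\theta):=\Pi(U_x+T\vartheta_x).\tag{3.1}$$
It is reversible under $\theta(t,x)\mapsto-\theta(-t,-x)$, so $\mathcal X$ maps odd functions to even functions. We look for real odd solutions on $\mathbb T^\nu$ of
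$$\mathcal F(\theta):=\omega\cdot\partial_\varphi\theta-\mathcal X(\theta)=0 .$$

### 3.2. Reconstruction of the patch

Let $\theta$ be such a solution, small and smooth. Assume that $\omega\cdot l$ satisfies a Diophantine condition on the sublattice $k(l)=0$.

The function $T_x-U\vartheta_x$ is independent of $x$, and
$$\partial_x\big(e^{i\vartheta}(T+iU)\big)=e^{i\vartheta}\big(T_x-U\vartheta_x+i(U_x+T\vartheta_x)\big).$$
Hence $\vartheta_t-U_x-T\vartheta_x$ is orthogonal to $e^{\pm i\vartheta}$. By (3.1) it has only the frequencies $0,\pm1$, so it is independent of $x$. It therefore equals $-\mathsf r$, where $\mathsf r=\langle T\vartheta_x\rangle_x$.

Let $\lambda_t=-\langle U\vartheta_x\rangle_x+i\mathsf r$. For a suitable $z_0(t)$, the curve $z=e^\lambda Z_++z_0$ satisfies $z_t=(T+iU)z_x$. The integral in (1.1) equals $i|e^\lambda|^{-\alpha}Uz_x$ up to a tangential term. So $z$ solves (1.1) in the time $t'$ defined by $dt'=\mathsf a\,dt$, where $\mathsf a=|e^\lambda|^\alpha$.

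The area and centroid of a patch are conserved, and we normalize them to $\pi$ and $0$. Then $\mathsf a$ and $e^{-\lambda}z_0$ are analytic functions of $\theta$. In polar coordinates the curve is $\sqrt{1+g(\varphi')}\,e^{ix}$, where $g$ is smooth and even and $\varphi'=\omega t+\mathtt j(x-\operatorname{Im}\lambda)$.

Write $\operatorname{Im}\lambda=\bar{\mathsf r}t+\tilde{\mathsf r}(\omega t)$ and $t'=\bar{\mathsf a}t+\tilde{\mathsf a}(\omega t)$. The functions $\tilde{\mathsf r},\tilde{\mathsf a}$ are odd and have only modes with $k=0$. Then
$$\Omega t'+\mathtt jx=\varphi'+\mathtt j\,\tilde{\mathsf r}(\varphi')+\Omega\,\tilde{\mathsf a}(\varphi'),\qquad\Omega:=(\omega-\bar{\mathsf r}\,\mathtt j)/\bar{\mathsf a}.\tag{3.2}$$
If $\tilde{\mathsf r}$ and $\tilde{\mathsf a}$ are small, the right side is a diffeomorphism of $\mathbb T^\nu$. In that case $g(\varphi')=\mathsf f(\Omega t'+\mathtt jx)$ with $\mathsf f$ even.

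At the linear level, $\theta=(j-j^{-1})\sin jx$ corresponds to $f=2\cos jx$. The linearization of (1.1) at the disk is $f_t=iW(D)f$ [GIP, §3.2]. Hence $\mathcal X'(0)=iW(D)$.

### 3.3. The linearized operator

**Proposition 3.1.** *There is $r_0>0$ such that, for every weight $w$, the map $\mathcal X$ is holomorphic and bounded in $\|\cdot\|_w$ on the complex ball $\mathcal U_w=\{\|\langle D\rangle^3\theta\|_w<r_0\}$. For $\theta\in\mathcal U_{w^+}$,*
$$\mathcal X'(\theta)\Pi=i\,(W(D)+p),\qquad p(\xi)=b\,\xi+p^0(\xi),$$
*where $\|b\|_{w^+}\le C$, $\langle b\rangle_x=0$ and $p^0=\sum p^0_n\in\Sigma^0$.*

*The functions $b$ and $p_n^0$ are independent of $w$ and $\delta$. They are holomorphic in $\theta$, vanish at $\theta=0$, and are covariant under translations of $\varphi$. For real odd $\theta$ and real $\xi$ they have real Fourier coefficients, and $b$ is real-valued.*

*Proof.* Kernels $\sum a_{l,n}e_le^{iny}$ form a Banach algebra with norm $\sum|a_{l,n}|w(l)e^{\delta\max(|k|,|n|)}$. In this norm, $g(x-y)$ is controlled by $\|g\|_{w^+}$, and $\Delta g/(1-e^{-iy})$ is controlled by $\|\langle D\rangle g\|_{w^+}$. Factors $e^{\pm ix}$ cancel in pairs and only shift the arguments of multipliers by one.

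It follows that $|\Delta Z|^2/\mathsf d^2$ is close to $1$. All the kernels below are then bounded holomorphic functions of $\theta$, with two derivatives to spare. Since $\int(e^{iny}-1)\mathsf d^{-\alpha}dy=-m(n)$, this proves the first claim.

With $\delta=0$, the same argument applies when $\theta$ also depends on $x$. Therefore $(\theta^c)'$ and $\langle\mathsf c'\rangle_x$ have polynomially bounded symbols, and are negligible. Here and below, primes denote derivatives in $\theta$.

For a kernel $a=\sum a_ne^{iny}$ put $I_ah=\int a\,\Delta h\,\mathsf d^{-\alpha}dy$. The symbol of $I_a$ is $\sum a_n(m(\xi-n)-m(n))$. Up to negligible terms,
$$U'h=I_ah+\frac\alpha2\sum_\pm I_{a^\pm}\partial_x^{-1}(e^{\pm i\vartheta}h),\qquad a=\frac{\mathsf d^\alpha\cos\Delta\vartheta}{|\Delta Z|^\alpha},\quad a^\pm=\frac{\mathsf d^\alpha\sin\Delta\vartheta}{|\Delta Z|^\alpha\,\Delta Z_\pm}.$$

Unit speed gives $a=1+O(y^2)$, that is, $\sum a_n=1$ and $\sum na_n=0$. By Taylor's formula and (2.1), $I_a-m(D)-\mathsf c\in\Sigma^{-1}$.

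At $y=0$ we have $a^\pm=\mp i\vartheta_xe^{\mp i\vartheta}$. Modulo $\Sigma^{-1}$, the two terms of the sum are therefore $\mp i\vartheta_xm(D)\partial_x^{-1}h$, and they cancel. Thus $U'-m(D)-\mathsf c\in\Sigma^{-1}$, and consequently $T'\in\Sigma^0$.

The formula follows with $b=T+\mathsf c+m(1)$. Since $p=0$ at $\theta=0$, we may subtract from each $p_n^0$ its value there. The remaining properties hold by construction and reversibility. ∎

We write $\mathcal U_s$ for the ball of width $s$.

### 3.4. Hypotheses on the tangential sites

Let $\bar\omega=(W(j_i))_i$. We look for formal solutions $\theta=\sum\epsilon^n\theta^{(n)}$, $\omega=\bar\omega+\sum\epsilon^n\omega^{(n)}$, starting from
$$\theta^{(1)}=\sum_i(j_i-j_i^{-1})\sqrt{j_i\zeta_i}\,\sin\varphi_i .$$
At order $n\ge2$, the modes $\pm\mathtt e_i$ determine $\omega^{(n-1)}$. The other modes determine an odd trigonometric polynomial $\theta^{(n)}$ of degree at most $n$, by division by $\bar\omega\cdot l-W(k(l))$.

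There are no three- or four-wave resonances, so this works through order three for any set of sites. It gives
$$\omega_i=W(j_i)+\epsilon^2\sum_nB(j_i,j_n)\zeta_n+\cdots .$$
The coefficient $B(\xi,j)$ depends only on $\xi$ and $j$. We extend it oddly in $\xi$, with $B=0$ for $|\xi|\le1$, and we put $\vec B(\xi)=(B(\xi,j_n))_n$.

The construction of Section 3.2 applies to formal series modulo $\epsilon^4$, because its divisors with $0<|l|\le3$ are nonzero by (2.3). By (3.2), the corresponding coefficients of $\Omega$ have the form
$$B^{\rm ph}(\xi,j)=B(\xi,j)-\mathsf r_j\,\xi-\mathsf a_jW(\xi).\tag{3.3}$$

We call $\xi\in\mathbb Z$ *normal* if $|\xi|\ne j_i$ for all $i$. The sites are *admissible* if the following conditions hold.

**(H1)** $\bar\omega\cdot l\ne W(k(l))$ for $4\le|l|\le100$.

**(H2)** The matrices $\mathbb A=(B(j_i,j_n))_{i,n}$ and $\mathbb A^{\rm ph}=(B^{\rm ph}(j_i,j_n))_{i,n}$ are invertible.

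**(H3)** Let $l\ne0$, and let $\xi$ and $\xi'=\xi+k(l)$ be normal and different from $\pm1$. If $\bar\omega\cdot l=W(\xi')-W(\xi)$, then $\mathbb A^Tl\ne\vec B(\xi')-\vec B(\xi)$.

### 3.5. Quasimodes at low frequency

Since $p=\Pi p\Pi$, we may keep the modes $|\xi|\le1$ as decoupled oscillators. From here through Section 8 we redefine $W(0)$ and $W(\pm1)$. We take three real numbers that are rationally independent modulo the rational span of the other values of $W$ on $\mathbb Z$. Put
$$L=L(\theta)=D_t-W(D)-p,\qquad P_\xi g=e^{-i\xi x}(W(D)+p)(e^{i\xi x}g).$$
On the range of $\Pi$ we have $\mathcal F'=iL$. There $L$ has a real matrix and exchanges odd and even functions.

**Lemma 3.2.** *Let $\theta=\epsilon\theta^{(1)}+\epsilon^2\theta^{(2)}+O(\epsilon^3)$ in the norm $\|\langle D\rangle^3\cdot\|^{(1)}_{s+\delta}$, with $s\le3$, and let $\omega=\bar\omega+\epsilon^2\mathbb A\zeta+O(\epsilon^3)$ in $C^1$. For normal $\xi$ put $\mu_\xi^0=W(\xi)+\epsilon^2\vec B(\xi)\cdot\zeta$. There are trigonometric polynomials $\psi_\xi$ with real coefficients such that*
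$$\|\psi_\xi-1\|_s^{(1)}\le C\epsilon\langle\xi\rangle^2,\qquad\|(D_t+\mu^0_\xi-P_\xi)\psi_\xi\|^{(1)}_s\le C\delta^{-C}\epsilon^3\langle\xi\rangle^3 .$$
*Moreover, for any sites, $\vec B(\xi)=o(\xi)$ and $|\vec B(\xi+1)-\vec B(\xi)|\le C$.*

*Proof.* Expand $p=\epsilon p^{(1)}+\epsilon^2p^{(2)}+\cdots$, and solve for $\psi_\xi=1+\epsilon\psi^{(1)}+\epsilon^2\psi^{(2)}$ order by order. The divisors are $\bar\omega\cdot l-W(\xi+k)+W(\xi)$ with $1\le|l|\le2$. They are nonzero because there are no three- or four-wave resonances. Since $k\neq0$, they tend to infinity with $|\xi|$. This gives the two bounds.

This computation is the linearization of the formal solution in the amplitude of an additional site $|\xi|$. So the second-order eigenvalue is $\vec B(\xi)\cdot\zeta$. Explicitly, it equals
$$p^{(2)}(\xi)_0+\sum_i\big(H_i(\xi)-H_i(\xi-j_i)\big),\qquad H_i(\xi)=\frac{p^{(1)}(\xi+j_i)_{-\mathtt e_i}\;p^{(1)}(\xi)_{\mathtt e_i}}{W(j_i)+W(\xi)-W(\xi+j_i)} .$$
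Up to exponentially small errors, these functions are holomorphic on the disks $|\xi-X|\le|X|/2$. There $H_i=O(X^2/\log|X|)$. Also $p^{(2)}(\xi)_0=O(1)$, because $\langle b\rangle_x=0$. Cauchy's estimates give the last two claims. ∎

## 4. The Newton iteration

From now on $\mathtt j$ is admissible. By (H1), truncating the formal series gives $\theta_0(\zeta)$ and $\omega(\zeta)$ with $\|\mathcal F(\theta_0)\|_3^{(2)}\le C\epsilon^{101}$ on $[\frac12,3]^\nu$. The frequency $\omega(\zeta)$ will not change again.

Define $N_0$ by $N_0(\log N_0)^{-3/2}=100\log(1/\epsilon)$, and put
$$N_n=(3/2)^nN_0,\qquad\sigma_n=e^{-N_n(\log N_n)^{-3/2}},\qquad\delta_n=(\log N_n)^{-5/4}.$$
Let $s_0=3$ and $s_{n+1}=s_n-2\delta_n$. Then
$$s_n>2,\qquad\sigma_0=\epsilon^{100},\qquad\sigma_n^{3/2}\le\sigma_{n+1}\le\sigma_n^{5/4},\qquad e^{-\delta_nN_n}\le\sigma_n^{10}.$$

Let $\Pi_N$ be the projection onto $\{[l]\le N,\ |k|\ge2\}$. Given $\theta_n$, consider the following property of a point $\zeta$. We abbreviate $N=N_n$ and $s=s_n-\delta_n$.

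**$(\mathrm I_n)$** There is a linear map $\mathbf T$ from even to odd functions, all with real coefficients and in the range of $\Pi_N$, such that
$$\|\mathbf Tg\|_s\le\sigma_n^{-1/40}\|g\|_s,\qquad\|L(\theta_n)\mathbf Tg-g\|_{s_{n+1}}\le\sigma_n^2\|g\|_s .$$

**Proposition 4.1.** *There are real odd trigonometric polynomials $\theta_n(\zeta)=\Pi\theta_n(\zeta)$ with the following properties. Put $\mathcal G_0=[1,2]^\nu$ and $\mathcal G_{n+1}=\{\zeta\in\mathcal G_n:(\mathrm I_n)\text{ holds}\}$. Then*
$$\|\langle D\rangle^3(\theta_{n+1}-\theta_n)\|^{(2)}_{s_{n+1}}\le\sigma_n^{4/5}\quad\text{for all }\zeta,$$
$$\|\mathcal F(\theta_n)\|^{(2)}_{s_n}\le\sigma_n\quad\text{if }\operatorname{dist}(\zeta,\mathcal G_n)\le3\sigma_n^{1/20}.$$

*Proof.* Suppose that $\theta_n$ has been constructed. Let $\zeta_0\in\mathcal G_{n+1}$, with its operators $\Pi_N$ and $\mathbf T$, and let $|\zeta-\zeta_0|\le3\sigma_n^{1/20}$. For $|l|\le4N^2$, the lengths $[l]$ at $\zeta$ and at $\zeta_0$ differ by at most one.

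Write $L_\zeta$ for $L(\theta_n)$ at $\zeta$. The matrix $\Pi_NL_\zeta\Pi_N$ and its first two derivatives are bounded by $N^C$. A Neumann series therefore defines
$$g=\big(1+\Pi_N(L_\zeta-L_{\zeta_0})\mathbf T\big)^{-1}\Pi_N\mathcal F(\theta_n),\qquad h=i\mathbf Tg.$$
The function $h$ is real and odd, and $\|g\|^{(2)}_s+\|h\|_s^{(2)}\le N^C\sigma_n^{37/40}$. Moreover,
$$\Pi_N(\mathcal F+\mathcal F'h)=\Pi_N(1-L_{\zeta_0}\mathbf T)g .$$
The other modes gain a factor $Ce^{-\delta_nN}$ in passing from width $s$ to width $s_{n+1}$. Hence $\|\mathcal F+\mathcal F'h\|^{(2)}_{s_{n+1}}\le\sigma_n^2$.

Take a maximal $\sigma_n^{1/20}$-separated set of such points $\zeta_0$. Glue the functions $h$ by cutoffs that are supported in their balls and sum to one near $\mathcal G_{n+1}$, up to distance $\sigma_n^{1/20}$. Two derivatives of the cutoffs cost $C\sigma_n^{-1/10}$. Add the result to $\theta_n$. The first bound follows, and the new residual is at most $C\sigma_n^{19/10}+C\sigma_n^{8/5}\le\sigma_{n+1}$. ∎

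Thus $\theta_\infty=\lim\theta_n$ exists for every $\zeta$, and
$$\|\langle D\rangle^3(\theta_\infty-\theta_n)\|_2^{(2)}\le2\sigma_n^{4/5},\qquad\|\mathcal F(\theta_\infty)\|_1^{(1)}\le C\sigma_n^{4/5}\ \text{ on }\mathcal G_n.\tag{4.1}$$
It remains to show that most $\zeta$ belong to every $\mathcal G_n$.

## 5. Quasimodes at high frequency

For a function $g=\langle g\rangle_x$ define
$$\mathcal E_\xi(u,g)=D_tu+g-e^{-u}P_\xi e^u .$$
If $\mu$ is a constant and $\xi=k(l)+n$, then
$$L(e^ue_le^{inx})=\big(\omega\cdot l-\mu+\mathcal E_\xi(u,\mu)\big)e^ue_le^{inx}.\tag{5.1}$$
The goal of this section is to make $\mathcal E_\xi$ small. Throughout, $X$ is an integer with $|X|$ large, $v=W'(X)$, and $(\log|X|)^{-2}\le\delta\le1$.

### 5.1. The local model

Let $\theta\in\mathcal U_{w^+}$. Let $W_n$ and $\pi_n$ be the Taylor coefficients at $X$ of $W$ and of $\sum_{n\le|X|/4}p^0_n$, respectively. Then $|W_n|\le Cv|X|(2/|X|)^n$ and $\|\pi_n\|_w\le C\delta^{-C}(2/|X|)^n$. For $Q=X+q$ put
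$$\mathcal R(Q)=W(Q)+bQ+\mathcal R^0(Q),$$
$$\mathcal R^0(Q)=\sum_{n\le\sqrt{|X|}}\Big[\pi_n(D+q)^n1+W_n\big((D+q)^n1-q^n\big)\Big].$$

**Lemma 5.1.** *Let $c_0=1/400$ and $w'=we^{|X|^{-1/4}|k|}$.*

1. *On $\|q\|_{w'}\le c_0|X|$, the map $\mathcal R^0$ is holomorphic in $(q,\theta)$, and*
$$\|\mathcal R^0\|_w\le C\delta^{-C}+Cv|X|^{-1}\|Dq\|_{w'}.$$
2. *Let $\xi\in\mathbb Z$, $\|\xi-X+Du\|_{w^+}\le c_0|X|$ and $\|u\|_{w^+}\le c_0\delta|X|$. Then*
$$\|e^{-u}P_\xi e^u-\mathcal R(\xi+Du)\|_w\le e^{-|X|^{1/3}}.$$

*Proof.* Dividing the margin $\delta$ into $n$ equal parts gives
$$\|(D+q)^ng\|_w\le(n/\delta+\|q\|_{w^+})^n\|g\|_{w^+}.$$
The same holds with $w'$ and $|X|^{-1/4}$ in place of $w^+$ and $\delta$. In every application below, the bracket is at most $|X|/50$. Part 1 now follows from the identity
$$(D+q)^n1-q^n=\sum_{i<n}(D+q)^{n-1-i}D(q^i).$$

For part 2, put $q=\xi-X+Du$. The term $b\xi$ of the symbol contributes exactly $bQ$. Replace $W+p^0$ by the polynomial $\sum_{n\le\delta|X|/100}(W_n+\pi_n)(\cdot-X)^n$. Its conjugate by $e^u$ is $\sum(W_n+\pi_n)(D+q)^n1$. This differs from $W(Q)+\mathcal R^0(Q)$ by at most $2^{-\sqrt{|X|}}$.

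It remains to estimate the error of this replacement at an integer $\xi'$.

- If $|\xi'-X|\le|X|/8$, the error is at most $e^{-\delta|X|/100}$.
- Otherwise it is at most $|X|^C\langle\xi'\rangle^2e^{\delta|\xi'-X|/50}$. In this case the corresponding modes of $e^u$ gain the factor $e^{-\delta|\xi'-\xi|}$.

The total contribution is at most $e^{2c_0\delta|X|-\delta|X|/100}$. ∎

### 5.2. Construction of the phases

Fix a smooth even function $\varrho$ that vanishes on $[-\frac14,\frac14]$ and equals one outside $[-\frac12,\frac12]$. We denote by $D_t^{-1}$ the multiplier
$$\varrho\big(\omega\cdot l\,\langle l\rangle^\tau/(\gamma\epsilon^2)\big)/(\omega\cdot l).$$
This multiplier and its $\zeta$-derivative are bounded by $C_\gamma\epsilon^{-2}\langle l\rangle^{2\tau+1}$.

**Proposition 5.2.** *Let $\theta=\epsilon\theta^{(1)}+O(\epsilon^2)$ in $\mathcal U_{s+\delta}$ be real and odd, with $s\le3$. There is $c_1>0$ such that, for complex $\xi$ with $|\xi-X|\le c_1|X|$, there are functions $u'$ and $g$, holomorphic in $\xi$, with $\langle u'\rangle_x=0$ and $g=\langle g\rangle_x$. Put*
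$$\mu=g_0,\qquad u=u'+D_t^{-1}g,\qquad E=D_tu'+g-\mathcal R(\xi+Du').$$

1. *We have*
$$\|Du'\|_s\le C\epsilon\frac{|X|}v,\qquad|\mu-W(\xi)|\le C\epsilon^2\frac{|X|}v,\qquad\|u\|_{s-\delta}\le C_\gamma\delta^{-C}\epsilon\frac{|X|}v .$$
2. *We have $\|E\|_s\le C\epsilon^2|X|$. The function $E$ has only modes with $|\omega\cdot l|\ge v/4$ or $|l|>\log^4|X|$.*
3. *Let $\delta$ be fixed, and let the assumption on $\theta$ hold with one $\zeta$-derivative. Then parts 1 and 2 hold with one $\zeta$-derivative, after a further loss $\delta$ of width.*
4. *For real $\xi$, all Fourier coefficients are real. If $\delta$ is fixed, then $\|\operatorname{Re}u\|_{s-2\delta}\le C_\gamma\epsilon$.*

*Proof.* Let $\chi$ be the multiplier $(1-\varrho(\omega\cdot l/v))1_{|l|\le\log^4|X|}$. Let $\mathfrak k$ be the multiplier $\chi k/(\omega\cdot l-vk)$, set equal to zero when $k=0$. Then $|\mathfrak k|\le2/v$. We solve
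$$q=\mathfrak k\,G(q),\qquad G(q)=\mathcal R(\xi+q)-vq,\tag{5.2}$$
among trigonometric polynomials of degree at most $\log^4|X|$ with $\|q\|_s\le c_1|X|$.

For such polynomials the weights $w$ and $w'$ are comparable. By Lemma 5.1 and Cauchy's estimate, the derivative of $\mathcal R^0$ is $O(v|X|^{-1}\log^C|X|)$. Thus $\|G'\|\le Cc_1v+C\le v/4$ for small $c_1$. Also $\|\mathfrak kG(0)\|_s\le C|X|/v$. So (5.2) is a contraction for every complex $\theta\in\mathcal U_{s+\delta}$, and its solution satisfies $\|q\|_s\le C|X|/v$.

Put $u'=D^{-1}q$ and $g=\langle G\rangle_x$. Then $E=-(1-\chi)(G-g)$, which has the stated support. Moreover,
$$G-W(\xi)=(W'(\xi)-v)q+b\xi+O(|X|/v).$$
The two explicit terms are $O(|X|)$ and have zero spatial mean. Hence $\|E\|_s\le C|X|$ and $\|g-W(\xi)\|_s\le C|X|/v$.

The functions $q$, $E$ and $g-W(\xi)$ are holomorphic in $\theta$, vanish at $\theta=0$, and are covariant under translations of $\varphi$. In particular, their linear terms are Fourier multipliers. We draw three consequences.

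- The linear term of $E$ vanishes on $\theta^{(1)}$.
- The linear term of $g$ vanishes identically, since $\langle\theta\rangle_x=0$.
- The quadratic term of $g$ at $\theta^{(1)}$ is constant, since $k(l)\ne0$ for $1\le|l|\le2$.

Taylor's formula gives the stated powers of $\epsilon$, together with $\|g-\mu\|_s\le C\epsilon^3|X|/v$. This proves parts 1 and 2. For part 3, differentiate (5.2) and use $|\partial_\zeta\mathfrak k|\le C\epsilon^2|l|/v^2$.

For part 4, note that the iteration for (5.2) preserves real coefficients. Let $q^*,g^*$ be the solution obtained by deleting $\mathcal R^0$. These functions are real-valued, because $b$ is real and $\mathfrak k$ is real and even. So $D^{-1}q^*+D_t^{-1}g^*$ is purely imaginary.

At width $s-\delta$, Lemma 5.1 gives $\|\mathcal R^0(\xi+q)\|\le C$. Hence $v\|q-q^*\|+\|g-g^*\|\le C$ on the complex ball. By the same Taylor argument, $q-q^*=O(\epsilon)$, and the nonconstant part of $g-g^*$ is $O(\epsilon^3)$. Part 4 follows. ∎

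Apply the proposition to $\theta_\infty$ with $s=7/4$ and $\delta=1/4$. The modes of $E$ satisfy $[l]\ge cA\log|X|$, where $c$ is independent of $A$. For large $A$ and integer $\xi$, Lemma 5.1 therefore gives
$$\|\mathcal E_\xi(u',g)\|_1^{(1)}\le|X|^{-M}.\tag{5.3}$$
This is where the wide strip is used.

**Lemma 5.3.** *Let $\theta=\theta_\infty$, and let $\xi\in\mathbb Z$ with $|\xi-X|\le c_1|X|$. Suppose that*
$$\langle\tilde u\rangle_x=0,\qquad\|D\tilde u\|_1\le|X|/\sqrt{\log|X|},\qquad\|\mathcal E_\xi(\tilde u,\tilde g)\|_1\le\rho.$$
*Then*
$$\|\tilde u-u'\|_{3/4}+\|\tilde g-g\|_{3/4}\le|X|^C(\rho+|X|^{-M}).$$
*The same holds with one $\zeta$-derivative in all the norms.*

*Proof.* Put $\tilde q=\chi D\tilde u$. As in (5.3), $\|D\tilde u-\tilde q\|_{7/8}\le|X|^{C-M}$. By Lemma 5.1,
$$(D_t-vD)\tilde u+\tilde g=G(\tilde q)$$
at width $3/4$, up to an error of the allowed size. Applying $\mathfrak k$ shows that $\tilde q$ is an approximate fixed point of the contraction (5.2). Taking spatial means then compares $\tilde g$ with $g$. For the derivative, differentiate both equations and subtract. All the derivatives of $G$ and $\mathfrak k$ that occur are bounded by $|X|^C$. ∎

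## 6. Reduction to a constant coefficients operator

In this section $L=L(\theta_\infty)$. We put $N_*=\epsilon^{-\mathsf b}$ and $\xi_*=N_*^{1/5}$. The goal is to bring $L$ to triangular form and to invert it at a small fixed width.

### 6.1. Conjugation by the quasimodes

We define $(u_\xi,\mu_\xi)$ for every $\xi\in\mathbb Z$.

- If $|\xi|>\xi_*$, we take $(u,\mu)$ from Proposition 5.2 with $X=\xi$.
- If $\xi$ is normal and $|\xi|\le\xi_*$, we take $(\log\psi_\xi,\mu^0_\xi)$ from Lemma 3.2. In particular, $u_0=0$.
- If $\xi=\pm j_i$, we take $\mu_\xi=\pm\omega_i$, and we define $u_\xi=O(\epsilon)$ by
$$e^{u_\xi}e_{\pm\mathtt e_i}=\Psi_i^\pm:=\frac{\partial_{\varphi_i}\theta_\infty\pm2i\zeta_i\partial_{\zeta_i}\theta_\infty}{\epsilon(j_i-j_i^{-1})\sqrt{j_i\zeta_i}}.$$

Lemma 5.3 compares the constructions with base points $\xi$ and $\xi+1$. It also compares $\mu_\xi$ with $\mu_\xi^0$ for $\xi_*<|\xi|\le N_*$; here the spatial mean of the phase is absorbed into $\tilde g$. We combine this with Cauchy's estimate in $\xi$ and with Lemma 3.2. For small $\mathsf b$ and large $M$ we obtain
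$$\|u_\xi-u_{\xi'}\|^{(1)}_{1/2}\le\epsilon^{1/2}|\xi-\xi'|,\qquad\|\operatorname{Re}u_\xi\|_{1/2}\le\epsilon^{1/2},\tag{6.1}$$
$$\begin{gathered}|\mu_\xi-\mu_\xi^0|^{(1)}\le\epsilon^{5/2}\quad\text{for normal }|\xi|\le N_*,\\ |\mu_\xi-W(\xi)-\mu_{\xi'}+W(\xi')|^{(1)}\le C\epsilon^2|\xi-\xi'|.\end{gathered}\tag{6.2}$$

Let $F$ be the operator with symbol $e^{u_\xi}$. For normal $\xi$, let $E_\xi$ be the error in (5.3) if $|\xi|>\xi_*$, and let $E_\xi=\mathcal E_\xi(u_\xi,\mu_\xi)$ otherwise. Lemma 2.1, applied to $e^{u_\xi}E_\xi$, produces a symbol $R$ with real coefficients and
$$\|R(\xi)\|^{(1)}_{2/5}\le\epsilon^{11/4}\langle\xi\rangle^{-10\tau}.$$
We set $R(\pm j_i)=0$.

For the tangential columns, we differentiate $\mathcal F(\theta_\infty)$ in $\varphi$ and in $\zeta$:
$$iL\,\partial_\varphi\theta_\infty=\partial_\varphi\mathcal F,\qquad iL\,\partial_{\zeta_i}\theta_\infty=\partial_{\zeta_i}\mathcal F-\partial_{\zeta_i}\omega\cdot\partial_\varphi\theta_\infty .$$
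Up to errors $O(\epsilon^{-1}\|\mathcal F(\theta_\infty)\|_1^{(1)})$, the operator $L$ therefore acts on the span of the $\Psi_i^\pm$ by a matrix $\mathsf N=O(\epsilon^2)$ with $\mathsf N^2=0$. By (H2), the range of $\mathsf N$ is the span of the $\partial_{\varphi_i}\theta_\infty$.

Suppose that $|\omega\cdot l|\ge\gamma\epsilon^2\langle l\rangle^{-\tau}$ for all $l\neq0$ with $k(l)=0$. Then (5.1) gives
$$LF=F(D_t-\mu+\mathsf N+R)+\mathsf E,\tag{6.3}$$
where $\mathsf E$ consists of the errors in the tangential columns.

### 6.2. KAM reducibility

Let $R^\perp$ be the block of $R$ that maps normal modes to normal modes, and put $\gamma_{l,\xi}=\gamma\epsilon^2\langle l\rangle^{-\tau}\langle\xi\rangle^{-2}$.

**Proposition 6.1.** *There are real $C^1$ functions $\mu^\infty_\xi(\zeta)$ and a symbol $Y$ on the normal modes such that*
$$|\mu_\xi^\infty-\mu_\xi|^{(1)}\le\epsilon^{5/2}\langle\xi\rangle^{-10\tau},\qquad\sup_\xi\|Y(\xi)\|_{3/10}\le\epsilon^{1/2},$$
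*with the following property. Let $\mathcal C$ be the set of $\zeta\in[1,2]^\nu$ such that, for all $l\ne0$,*
$$|\omega\cdot l-\mu^\infty_{k(l)}|\ge\gamma_{l,0},\qquad|\omega\cdot l-\mu^\infty_{\xi+k(l)}+\mu^\infty_\xi|\ge\gamma_{l,\xi},\tag{6.4}$$
*whenever the indices of $\mu^\infty$ are normal. Then on $\mathcal C$ the identity (6.3) holds, and*
$$(D_t-\mu+R^\perp)(1+Y)=(1+Y)(D_t-\mu^\infty).$$

*Proof.* Put $\kappa_0=\epsilon^{3/4}$, $\kappa_{n+1}=\kappa_n^{3/2}$ and $K_n=\kappa_n^{-1/(2\tau+4)}$. Let the widths $t_n$ decrease from $2/5$ to $3/10$, in steps comparable to $\langle n\rangle^{-2}$.

Suppose that at step $n$ we have an operator $D_t-\mu+R$ with $\|R(\xi)\|_{t_n}^{(1)}\le\epsilon^2\kappa_n\langle\xi\rangle^{-10\tau}$. Put $\Delta=\omega\cdot l-\mu_{\xi+k}+\mu_\xi$, and define
$$Y_n(\xi)_l=-R(\xi)_l\,\varrho(\Delta/\gamma_{l,\xi})/\Delta\qquad(0<|l|\le K_n).$$
Since $|\partial_\zeta\Delta|\le C\epsilon^2|l|$, we have $\|Y_n(\xi)\|^{(1)}\le C_\gamma\langle n\rangle^C\kappa_n$ at the width $(t_n+t_{n+1})/2$.

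Let $R_0$ be the mode $l=0$ of $R$, and let $R_>$ be its part with $|l|>K_n$. Define
$$\mu^+=\mu-R_0,\qquad R^+=(1+Y_n)^{-1}(R_>+RY_n-Y_nR_0).$$
Then $\|R^+(\xi)\|^{(1)}_{t_{n+1}}\le C_\gamma\langle n\rangle^C\epsilon^2\kappa_n^2\langle\xi\rangle^{-10\tau}$. So the iteration converges for every $\zeta$, and all coefficients remain real. We put $1+Y=(1+Y_0)(1+Y_1)\cdots$. On the tangential modes we set $\mu^\infty=\mu$.

Now let $\zeta\in\mathcal C$ and $|l|\le K_n$. The divisor $\Delta$ at step $n$ differs from its limit by at most $C\epsilon^2\kappa_n\langle l\rangle^2\langle\xi\rangle^{-2}\le\gamma_{l,\xi}/2$. Hence all the cutoffs equal one, and each step is an exact conjugation. The condition needed for (6.3) is the case $\xi=k(l)=0$ of (6.4). ∎

### 6.3. Measure of the parameter set

**Proposition 6.2.** *We have $|[1,2]^\nu\setminus\mathcal C|\le C\gamma$.*

*Proof.* Let $\Delta(\zeta)$ be one of the divisors in (6.4), and put $\xi'=\xi+k(l)$. For the first family, take $\xi=0$ and omit the term $\mu_\xi^\infty$. We may assume that $|\Delta|<\gamma_{l,\xi}$ at some point. We claim that $\Delta$ has derivative at least $c\epsilon^2$ in a fixed direction, on the whole cube.

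By (6.2) and Proposition 6.1,
$$\nabla_\zeta\Delta=\epsilon^2\big(\mathbb A^Tl+O(|k|)+O(\epsilon|l|)\big),\qquad|W(\xi')-W(\xi)|\le C|l| .$$
By (2.2), the second bound gives $|k|=o(|l|)$ as $|l|\to\infty$. So (H2) proves the claim when $k=0$, and when $|l|$ exceeds a constant independent of $\gamma$.

By (2.2) again, only finitely many pairs $(l,\xi)$ remain. For small $\epsilon$ they must be exact resonances of the linear frequencies. They cannot involve the three artificial frequencies. For these pairs,
$$\epsilon^{-2}\nabla_\zeta\Delta\to\mathbb A^Tl-\vec B(\xi')+\vec B(\xi),$$
which is nonzero by (H3). This proves the claim.

Each condition therefore removes a set of measure at most $C\gamma\langle l\rangle^{-\tau}\langle\xi\rangle^{-2}$. It remains to sum over $l$ and $\xi$. ∎

### 6.4. An inverse at small width

**Lemma 6.3.** *Let $\zeta\in\mathcal C$, $l_0\in\mathbb Z^\nu$, $\xi=k(l_0)$ and $\|g\|_{1/2}\le1$. Then*
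$$L(e^{u_\xi}e_{l_0}a)=e^{u_\xi}e_{l_0}(g+r)+\mathbf c\cdot\partial_\zeta\theta_\infty$$
*for some functions $a,r$ and some $\mathbf c\in\mathbb C^\nu$ with*
$$\|a\|_{1/5}+e^{[l_0]/5}|\mathbf c|\le\epsilon^{-4}\langle l_0\rangle^C,\qquad\|r\|_0\le\epsilon^{-4}\langle l_0\rangle^C\|\mathcal F(\theta_\infty)\|_1^{(1)}.$$

*Proof.* By Lemma 2.1, $e^{u_\xi}e_{l_0}g=F\tilde g$ with $\sum|\tilde g_l|e^{2[l-l_0]/5}\le2$. We solve the triangular system in (6.3) with right side $\tilde g$.

On the normal modes we use Proposition 6.1 and the first condition in (6.4).

The tangential modes split into blocks $\{l'\pm\mathtt e_i\}_i$ with $k(l')=0$. On such a block the operator is $\omega\cdot l'+\mathsf N$. For $l'\ne0$ its inverse is
$$(\omega\cdot l')^{-1}-(\omega\cdot l')^{-2}\mathsf N=O_\gamma\big(\epsilon^{-2}\langle l'\rangle^{2\tau}\big).\tag{6.5}$$
For $l'=0$ we solve modulo the span of the $\partial_{\zeta_i}\theta_\infty$, with a loss $C\epsilon^{-2}$.

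The solution is bounded by $C_\gamma\epsilon^{-2}\langle l_0\rangle^C$ in the weight $e^{[l-l_0]/4}$. Now apply $F$ and $\mathsf E$, and factor out $e^{u_\xi}e_{l_0}$. By (6.1), this costs at most $Ce^{\epsilon^{1/2}|k(l-l_0)|}$ on the mode $l$. ∎

## 7. Approximate inverse

In this section we recover the width that was lost in Section 6.

**Proposition 7.1.** *If $\zeta\in\mathcal C\cap\mathcal G_n$, then $(\mathrm I_n)$ holds.*

Fix such a point $\zeta$. We write
$$N=N_n,\qquad s=s_n-\delta_n,\qquad L=L(\theta_n),\qquad\Lambda=\log N,\qquad\mathsf K=CN\Lambda^{-7/4}.$$
No dependence on parameters is needed in this section.

### 7.1. Reduction to one mode

**Lemma 7.2.** *Let $\hat u_\xi$, $d$ and $\phi$ satisfy the hypotheses of Lemma 2.1, with $\hat u_0=0$, $d\le\mathsf K$ and $|\phi(l)-s[l]|\le\mathsf K$. Put $f_l=e^{\hat u_{k(l)}}e_l$. Suppose that for each $l_0$ with $[l_0]\le N$ there is a function $a$ with $\|a\|_s\le\epsilon^{-2}e^{\mathsf K}$ and*
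$$L(f_{l_0}a)=f_{l_0}(1+r)+(\text{an odd function}),\qquad\sum_l|r_l|e^{\Phi(l)}\le\frac14.\tag{7.1}$$
*Here $\xi=k(l_0)$ and*
$$\Phi(l)=\phi(l_0+l)-\phi(l_0)+2d(\xi,\xi+k(l)).$$
*Then $(\mathrm I_n)$ holds.*

*Proof.* By Lemma 2.1, $f_{l_0}r=\sum c_lf_l$ with $\sum|c_l|e^{\phi(l)}\le\frac12e^{\phi(l_0)}$. The same lemma expands any $g$ in the functions $f_l$, with $\sum|c_l|e^{\phi(l)}\le2e^{3\mathsf K}\|g\|_s$.

Solve for the terms with $[l]\le N$ by (7.1), set the other terms aside, and repeat with the new error. The resulting series converges geometrically. It gives a function $h$, linear in $g$, with
$$Lh=g+\sum_{[l]>N}c_l'f_l+\text{odd},\qquad\epsilon^2\|h\|_s+\sum|c'_l|e^{s[l]}\le e^{C\mathsf K}\|g\|_s .$$

Let $g$ be as in $(\mathrm I_n)$. Apply $\Pi$ to $h$, take real parts of the coefficients, and take the odd part. This removes the odd term from the equation. Finally apply $\Pi_N$, and call the result $\mathbf Tg$.

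The bound on $\mathbf T$ follows from $\epsilon^{-2}\le\sigma_n^{-1/50}$ and $e^{C\mathsf K}=\sigma_n^{-o(1)}$. At width $s_{n+1}=s-\delta_n$, the terms set aside and the truncation error gain a factor $e^{-\delta_nN/2}\le\sigma_n^5$. ∎

If $N\le N_*$, we take $\hat u=0$, $d=0$ and $\phi(l)=s[l]$.

- For normal $\xi$, we put $a=\psi_\xi/(\omega\cdot l_0-\mu_\xi^0)$. Since $|l_0|\le N^2$, the divisor is at least $c\gamma\epsilon^2N^{-2\tau}$, by (6.2) and (6.4).
- For tangential $\xi$, we solve the block as in the proof of Lemma 6.3, using the functions $\Psi_i^\pm$ formed from $\theta_0$.

In both cases $\|r\|_s\le C_\gamma\epsilon N^C\le\frac14$ if $\mathsf b$ is small. From now on we assume that $N>N_*$.

### 7.2. Quasimodes on the full strip

Put
$$\delta=(\log\Lambda)^{-2},\qquad\delta_*=\Lambda^{-3/4},\qquad\eta=\Lambda^{-9/10},\qquad\kappa=e^{-\sqrt\Lambda}.$$
Define $\Xi$ by $W(\Xi)=4N$. Then $N^{1/2}\le\Xi\le CN/\Lambda$.

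Let $n'$ be the first index with $\sigma_{n'}\le e^{-\Lambda^2}$, and put $\theta^\flat=\theta_{n'}$. Since $N_{n'}\le\Lambda^3$, the function $\theta^\flat$ is controlled at width $s+10\delta$. It lies within $e^{-\Lambda^2/2}$ of $\theta_n$ in $\mathcal U_{s_n}$, and within the same distance of $\theta_\infty$ in $\mathcal U_2$. We write $\mathcal E^\flat$ for the error $\mathcal E$ formed with $\theta^\flat$.

**Lemma 7.3.** *There are phases $\hat u_\xi$, which vanish unless $N^{1/4}/2\le|\xi|\le2\Xi$, and a set $\mathcal B$ with $[-N^{1/4},N^{1/4}]\subset\mathcal B\subset[-\Xi,\Xi]$, such that the following holds.*

1. *The set $\mathcal B$ is a union of at most $\Lambda^C$ intervals, and $|\mathcal B|+|W(\mathcal B)|\le N\Lambda^{-4}$.*
2. *We have $\|\hat u_{\xi+1}-\hat u_\xi\|_{s+\delta}\le\eta$. For $|\xi|\le\Xi$ we have $\|\hat u_\xi-u_\xi\|_{1/2}\le N^{1/4}$.*
3. *For $|\xi|\le\Xi$ we have $\|\mathcal E^\flat_\xi(\hat u_\xi,\mu_\xi^\infty)\|_s\le\kappa^2N$. If also $\xi\notin\mathcal B$, this norm is at most $C\epsilon^{5/2}N^{-2\tau}$.*

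*Proof.* **Step 1: windows.** Divide the range $N^{1/4}/2\le|\xi|\le2\Xi$ into intervals, each of length comparable to $|X|$ and within $c_1|X|/2$ of a base point $X$. Divide each interval into *windows* of length comparable to $|X|\Lambda^{-8\nu-10}$.

Apply Proposition 5.2 to $\theta^\flat$ at width $s+9\delta$. Since $\zeta\in\mathcal C$, we have $D_tu+\mu-\mathcal R(\xi+Du)=E$. By the support property of $E$,
$$\|u\|_{s+8\delta}=o(\eta|X|),\qquad\|E\|_{s+8\delta}\le\epsilon^2\kappa^5|X| .$$

If $\alpha>1$, all the modes of $E$ have $|l|>\log^4|X|$. So $E$ is smaller than every power of $N$, and we call every window *good*.

If $\alpha=1$, we call a window *good* if, throughout the window,
$$|\omega\cdot l-k\,\partial_\xi\mu|\ge|k|\Lambda^{-4\nu-5}\qquad\text{for all }|l|\le\Lambda^4.\tag{7.2}$$
In this case $|\partial_\xi^2\mu|$ is comparable to $1/|X|$. There are $O(\Lambda^{4\nu})$ conditions, so the proportion of windows that are not good is $O(\Lambda^{-5})$. On a good window, (7.2) persists with a factor $\frac12$ on the complex neighborhood whose radius is the length of the window.

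**Step 2: improvement on a good window, for $\alpha=1$.** Put $\beta=\partial_\xi u$ and $V=W'(\xi+Du)+b$. Differentiate the equation for $u$ in $\xi$, and use Cauchy's estimate for $E$ and $\mathcal R^0$. At width $s+7\delta$ this gives
$$\|\beta\|\le\eta,\qquad D_t\beta+\partial_\xi\mu-V(1+D\beta)=O(\kappa^5).$$
The functions $g_l=e^{k\beta}e_l$ therefore satisfy
$$(D_t-VD)g_l=\big(\omega\cdot l-k\,\partial_\xi\mu+k\,O(\kappa^5)\big)g_l .\tag{7.3}$$

We keep $\beta$, $V$ and $\partial_\xi\mu$ fixed, and iterate starting at width $s+6\delta$. Given the current error $E$, write $E=\sum c_lg_l$ by Lemma 2.1, applied with the phases $k\beta$. Subtract $c_0$ from the current eigenvalue, and add to the current phase the function
$$y=-\sum_{0<|l|\le\Lambda^4}\frac{c_l\,g_l}{\omega\cdot l-k\,\partial_\xi\mu}.$$

Each step is allowed to lose the width $\Lambda^{-4/5}$, which is much larger than $\eta$. By (7.2) and (6.4),
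$$\|Dy\|\le\Lambda^C\|E\|,\qquad\|y\|\le\epsilon^{-2}\Lambda^C\|E\|.$$
The factor $\epsilon^{-2}$ comes only from the terms with $k=0$. For these terms (7.3) is exact, and they do not enter $\mathcal R$. The new error has three parts:

- the tail $|l|>\Lambda^4$, which is at most $e^{-\Lambda}\|E\|$;
- the error from (7.3), which is at most $\kappa^5\Lambda^C\|E\|$;
- the difference $\mathcal R(Q+Dy)-\mathcal R(Q)-VDy$, where $Q$ is the current value of $\xi+Du$.

The last part is also at most $\kappa^5\Lambda^C\|E\|$. Indeed, $Q$ stays within $\kappa^5\Lambda^C|X|$ of its initial value, $W''=O(1/|X|)$, and the derivative of $\mathcal R^0$ is $O(\Lambda^C/|X|)$.

Thus each step gains a factor $\kappa$. After $\lceil\Lambda^{3/5}\rceil$ steps we have lost less than $\delta$ in width, and the error is at most $|X|e^{-\Lambda^{11/10}}$. The total change of the phase is holomorphic in $\xi$ and is bounded by $\kappa^4|X|$.

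**Step 3: comparison.** Each window $I$ now carries a pair $(u^I,\mu^I)$, defined on a neighborhood of $I$. We use the improved pair if Step 2 applies, and the original pair otherwise. We normalize $u^I$ to have zero mean on $\mathbb T^\nu$. By Cauchy's estimate, $\|\partial_\xi u^I\|_{s+5\delta}=o(\eta)$.

At integers $\xi$, Lemma 5.1 converts the model errors into exact errors. In every window, $\|\mathcal E_\xi^\flat(u^I,\mu^I)\|_1\le|X|^{-M}$. In a good window, the error at width $s$ is smaller than every power of $N$.

By Cauchy's estimate in $\theta$, replacing $\theta^\flat$ by $\theta_\infty$ changes the error at width $1$ by at most $N^Ce^{-\Lambda^2/2}$. Lemma 5.3 and (6.4) then give, for large $M$,
$$\|u^I-u_\xi\|_{1/2}+|\mu^I-\mu_\xi|\le\epsilon^{-3}|X|^{C-M}\le\epsilon^3N^{-2\tau}.\tag{7.4}$$
So the phases of adjacent windows differ by at most $1$ at width $1/2$, and by at most $|X|$ at width $s+5\delta$. By interpolation, they differ by at most $\kappa^4|X|$ at width $s+4\delta$.

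**Step 4: gluing.** Glue adjacent phases by linear cutoffs, on zones whose length is $\Lambda^{-5}$ times that of a window. Then taper linearly to zero on $N^{1/4}/2\le|\xi|\le N^{1/4}$ and on $\Xi\le|\xi|\le2\Xi$.

Let $\mathcal B$ be the part of $[-\Xi,\Xi]$ covered by $[-N^{1/4},N^{1/4}]$, the gluing zones, and the windows that are not good. Parts 1 and 2 follow.

Gluing changes the error by at most $\Lambda^Cv\kappa^4|X|\le\kappa^3N$. For $|\xi|\le N^{1/4}$, the error is $O(N^{1/2})$. Part 3 now follows from (7.4) and the bound $|\mu^\infty_\xi-\mu_\xi|\le\epsilon^{5/2}\langle\xi\rangle^{-10\tau}$. ∎

We next pass from $\theta^\flat$ to $\theta_n$. Put
$$w_*(l)=\exp\big(s[l]-\delta_*\min(|k(l)|,\Xi)\big),$$
and let $\|\cdot\|_{w_*}$ be the corresponding weighted sum. We claim that, for $\theta\in\mathcal U_{s_n}$, $|\xi|\le2\Xi$ and $k'\in\mathbb Z$,
$$\|e^{-\hat u_\xi}P_{\xi+k'}e^{\hat u_\xi}\|_{w_*}\le N^Ce^{C\eta|k'|}.\tag{7.5}$$

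The algebra property bounds the left side, even at width $s$, by $N^C\langle k'\rangle^2e^{2\|\hat u_\xi\|_s}$. This suffices if $\hat u_\xi=0$ or $|k'|\ge c_0|\xi|/2$. It also suffices for the modes with $|k(l)|\ge\Xi$, because $4\eta\le\delta_*$. For the remaining modes, use Lemma 5.1 with $X=\xi$, $w=e^{s[l]-\delta_*|k|}$ and margin $\delta_*$. This proves (7.5). The same proof gives the bound at width $0$ for $\theta\in\mathcal U_2$.

By (7.5) and Cauchy's estimate, replacing $\theta^\flat$ by $\theta_n$ changes $\mathcal E_\xi$ by at most $N^Ce^{-\Lambda^2/2}$ in $\|\cdot\|_{w_*}$. Thus part 3 of Lemma 7.3 holds for $\theta_n$ in this norm, up to a factor two.

### 7.3. The flattened weight

Let $\mathcal T$ be the $\kappa N$-neighborhood of $\{\mu^\infty_\xi:\xi\in\mathcal B\cap\mathbb Z\}$. Let $\mathcal T^*$ and $\mathcal B^*$ be the $N^{9/10}$-neighborhoods of $\mathcal T$ and $\mathcal B$. By Lemma 7.3 and (6.2), $|\mathcal T^*|+|\mathcal B^*|\le N\Lambda^{-2}$. Define
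$$\begin{aligned}\phi(l)={}&sA\,\big|[0,\omega\cdot l]\setminus\mathcal T^*\big|+\int_{[0,k(l)]\setminus\mathcal B^*}\big(s-2\delta_*1_{|\xi|\le3\Xi}\big)d\xi+s\max(|l|^{1/2},N^{9/10}),\\ d(\xi,\xi')={}&\eta\,\big|[\xi,\xi']\cap[-3\Xi,3\Xi]\big|.\end{aligned}$$
Intervals are taken without orientation. Since $\delta_*\Xi\le CN\Lambda^{-7/4}$, these functions satisfy the hypotheses of Lemma 7.2.

We always have $\Phi(l)\le s[l]$. If $|\xi|\le2\Xi$, then $e^\Phi\le w_*$.

If $\xi\in\mathcal B$ and $\omega\cdot l_0\in\mathcal T$, the weight is nearly constant around $l_0$. More precisely,
$$\Phi(l)\le o(\sqrt N)\quad\text{for }[l]\le5\sqrt N,\qquad e^{\Phi(l)}\le e^{-5\sqrt N}w_*(l)\quad\text{for }[l]>5\sqrt N.\tag{7.6}$$
Indeed, the first two terms of $\phi$ do not change until $|\omega\cdot l|$ or $|k(l)|$ exceeds $N^{9/10}$. The third term increases by at most $s\big(\sqrt{|l|+N^{9/5}}-N^{9/10}\big)$. This gives the first bound. It also gives $\log w_*(l)-\Phi(l)\ge\min([l],N^{9/10})$, and hence the second bound.

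### 7.4. Proof of Proposition 7.1

We verify (7.1) for $[l_0]\le N$ and $\xi=k(l_0)$. In the first three cases we take $a=(\omega\cdot l_0-\mu)^{-1}$ for a suitable $\mu$. By (5.1), $r=a\,\mathcal E_\xi(\hat u_\xi,\mu)$.

**Case 1: $|\xi|>\Xi$.** Take $\mu=W(\xi)$. The divisor is at least $|W(\xi)|/2$.

If $|\xi|>2\Xi$, the error is $\|p(\xi)\|_s\le C|\xi|$. If $|\xi|\le2\Xi$, we use $\|D\hat u_\xi\|_s=o(|\xi|)$, Lemma 5.1 for $\theta^\flat$, and the comparison after (7.5). They bound the error in $\|\cdot\|_{w_*}$ by $o(|W(\xi)|)$. In both cases (7.1) follows.

**Case 2: $|\xi|\le\Xi$ and $\xi\notin\mathcal B$.** Take $\mu=\mu^\infty_\xi$. The divisor is at least $c\gamma\epsilon^2N^{-2\tau}$, and the error is at most $C\epsilon^{5/2}N^{-2\tau}$.

**Case 3: $\xi\in\mathcal B$ and $\omega\cdot l_0\notin\mathcal T$.** Take $\mu=\mu_\xi^\infty$. The divisor is at least $\kappa N$, and the error is at most $2\kappa^2N$.

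**Case 4: $\xi\in\mathcal B$ and $\omega\cdot l_0\in\mathcal T$.** Apply Lemma 6.3 to $g=e^{\hat u_\xi-u_\xi}$. Both $g$ and $1/g$ have norm at most $e^{N^{1/4}}$ at width $1/2$. Using (4.1), we obtain
$$L(\theta_\infty)(f_{l_0}a_\infty)=f_{l_0}(1+r_\infty)+\mathbf c\cdot\partial_\zeta\theta_\infty,$$
where
$$\|a_\infty\|_{1/5}+e^{[l_0]/5}|\mathbf c|\le e^{N^{1/3}},\qquad\|r_\infty\|_0\le e^{-\sqrt N}.$$

Let $a$ be the truncation of $a_\infty$ to $[l]\le\sqrt N$. As the odd function in (7.1), take $\mathbf c\cdot\partial_\zeta\theta_n$ if $[l_0]\le\sqrt N$, and zero otherwise. This defines $r$.

At width $0$, the truncation is controlled by (7.5). The replacement of $\theta_\infty$ by $\theta_n$ is controlled by (7.5), Cauchy's estimate and (4.1). For the term containing $\mathbf c$ we use $\|\hat u_\xi\|_s\le\eta[l_0]$. In the norm $\|\cdot\|_{w_*}$ we apply (7.5) directly to $a$. Since $s\le3$, we find
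$$\|r\|_0\le e^{-\sqrt N/10},\qquad\|r\|_{w_*}\le e^{4\sqrt N}.$$
By (7.6),
$$\sum_l|r_l|e^{\Phi(l)}\le e^{o(\sqrt N)-\sqrt N/10}+e^{-\sqrt N}\le\frac14 .$$

In all four cases $\|a\|_s\le\epsilon^{-2}e^{\mathsf K}$, so Lemma 7.2 applies. ∎

## 8. Proof of Theorem 1.1

Let $\zeta\in\mathcal C$. By Proposition 7.1 and induction, $\zeta\in\mathcal G_n$ for all $n$. By (4.1), $\mathcal F(\theta_\infty)=0$. Since $\|\theta_\infty\|_2<\infty$, this solution is smooth on $\mathbb T^\nu$ and analytic in $(t,x)$.

Apply Section 3.2. As in the proof of Proposition 5.2, the nonconstant parts of $\mathsf r$ and $\mathsf a$ are $O(\epsilon^3)$. By (6.4), $\tilde{\mathsf r}$ and $\tilde{\mathsf a}$ are $O_\gamma(\epsilon)$. We obtain a solution of (1.1), analytic in space and time, with
$$\mathsf f=2\epsilon\sum_i\sqrt{j_i\zeta_i}\cos\varphi_i+O_\gamma(\epsilon^2).$$

Formula (3.2) defines a $C^1$ map $\Omega(\zeta)$ on the whole cube, with $\partial_\zeta\Omega=\epsilon^2(\mathbb A^{\rm ph}+O(\epsilon))$. By (H2), its components are rationally independent outside a null set, which we remove. Finally, let $\gamma=\gamma(\epsilon)$ tend to zero sufficiently slowly, and use Proposition 6.2. This proves part 1.

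Part 2 is the following statement. It says that the only growth in the linearized equation is a drift along the torus.

**Proposition 8.1.** *Let $\zeta\in\mathcal C$ and $r\ge0$. Let $h$ solve the linearization of (3.1) at $\theta_\infty(\omega t+\mathtt jx)$, with any datum $h(0)\in\Pi H^r(\mathbb T)$. Then there is a constant vector $\mathbf c$ such that*
$$\sup_{t\in\mathbb R}\big\|h(t)-t\,\mathbf c\cdot(\partial_\varphi\theta_\infty)(\omega t+\mathtt j\,\cdot)\big\|_{H^r}\le C_{r,\epsilon}\|h(0)\|_{H^r}.$$

*Proof.* At a fixed time $t$, the operator $F$ maps $e^{i\xi x}$ to $e^{i\xi x+u_\xi}$. By (6.1),
$$\|u_\xi+\overline{u_{\xi'}}\|_{1/2}\le\epsilon^{1/2}(2+|\xi-\xi'|).$$
So the entries of $F^*F-1$ are bounded by $C\epsilon^{1/2}e^{-|\xi-\xi'|/4}$. Thus $F$ is bounded above and below on $L^2$. By Lemma 2.1 its range contains every $e^{i\xi x}$, so it is onto.

The entries of $F$ are bounded by $e^{\epsilon^{1/2}|\xi|-|\xi-\xi'|/2}$. They are therefore exponentially small between non-adjacent dyadic blocks. Hence $F$, $F^*$ and $F^{-1}=(F^*F)^{-1}F^*$ are bounded on every $H^r$, uniformly in $t$. The same is true of $(1+Y)^{\pm1}$.

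Now $\mathsf E=0$ in (6.3). By Proposition 6.1, the normal part of $F^{-1}h$ equals $(1+Y)e^{i\mu^\infty t}h^0$ for a fixed $h^0\in H^r$. It is therefore bounded in $H^r$.

Remove the factors $e^{\pm i\omega_it}$ from the tangential part, and call the result $y$. Then $(D_t+\mathsf N)y$ is a series with frequencies $\mu^\infty_{k(l)}-\omega\cdot l$ and coefficients $O(e^{-[l]/4}\|h(0)\|_{L^2})$. By (6.4) and the formula in (6.5), this equation has a bounded particular solution.

The homogeneous solutions are $(1-it\mathsf N)y^0$. The range of $\mathsf N$ corresponds to the span of the $\partial_{\varphi_i}\theta_\infty$, which gives the claim. ∎

## Appendix A. Analysis of the non-resonance conditions

In this appendix we prove Theorem 1.2. The function $W$ has its original values on $|\xi|\le1$.

### A.1. Expression of $B$

We use the expansion of (1.1) in polar coordinates from [GIP, §3.2]. It extends to $\alpha=1$ by continuity. In our normalization it reads
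$$f_t=iW(D)f+\partial_x\big(\mathsf q_2[f,f]+\mathsf q_3[f,f,f]\big)+O(f^4),$$
where $\mathsf q_2$ and $\mathsf q_3$ are symmetric multipliers. The first one is
$$\mathsf q_2(\xi,j)=-\tfrac\alpha8\big(m(\xi)+m(j)+m(\xi+j)-2m(1)\big).$$
The value $\mathsf q_3(\xi,j,-j)$ equals $-\frac\alpha{24}K(\xi,j)$ plus a fixed linear combination of $1$, $m(\xi)$, $m(j)$ and $m(\xi+j)+m(\xi-j)$. Here
$$K(\xi,j)=\int_{\mathbb T}\frac{(1-\cos\xi y)(2-2\cos jy)}{\mathsf d(y)^{2+\alpha}}dy=\sum_{|n|<j}(j-|n|)\big(m(\xi+n)-m(n)\big).$$

We also put
$$\tilde K(\xi,j)=\sum_{|n|<j}(j-|n|)\big(m(\xi+n)-m(\xi)\big).$$
By (2.1), $|\tilde K|\le Cj^4|\xi|^{\alpha-3}$ for $|\xi|\ge2j$, and $|\tilde K|\le Cj^{1+\alpha}\log(3j/|\xi|)$ for $1\le|\xi|\le2j$. Hence, for all $\xi$,
$$|\xi\tilde K(\xi,j)|\le Cj^{2+\alpha}.\tag{A.1}$$
In this subsection the constants depend only on $\alpha$.

**Lemma A.1.** *For $\xi,j\ge2$,*
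$$B(\xi,j)=-\tfrac\alpha8\,j\,\big[2\xi\tilde K(\xi,j)-1_{\xi=j}\,jK(j,j)+E_j(\xi)\big].$$
*The odd extension of $E_j$ satisfies*
$$|E_j(\xi)-E_j(\xi')|\le Cj^{\alpha-1/2}(j+|\xi-\xi'|).$$
*For $\xi/j$ bounded,*
$$B^{\rm ph}(\xi,j)=-\tfrac\alpha8\,j\,\big[(2-1_{\xi=j})\,\xi K(\xi,j)+O(j^{\alpha+1/2})\big].$$

*Proof.* Put
$$H(\xi)=\frac{\xi(\xi+j)\,\mathsf q_2(\xi,j)^2}{W(\xi+j)-W(\xi)-W(j)}.$$
Solving the polar equation through order three gives
$$\frac{B^{\rm ph}(\xi,j)}j=\begin{cases}6\xi\,\mathsf q_3(\xi,j,-j)-4\big(H(\xi)-H(\xi-j)\big),&\xi\ne j,\\[2pt] 3j\,\mathsf q_3(j,j,-j)-2H(j),&\xi=j.\end{cases}$$
By (2.3), all terms other than those containing $K$ are $O(j^\alpha\log^2j)$ when $\xi/j$ is bounded. This proves the last claim.

Next let $\xi$ lie in the sector $|\operatorname{Im}\xi|\le\operatorname{Re}\xi$, with $\operatorname{Re}\xi\ge C_1j$ and $C_1$ large. Call a function *small* if it is holomorphic there, is $O(j^{\alpha-1}\log^2j)$, and tends to zero at infinity.

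Put $\bar\xi=\xi+j/2$, and write the denominator of $H$ as $jV$. By (2.1), up to errors $O(j^2|\xi|^{\alpha-3})$,
$$V=\alpha m(\bar\xi)+c_j,\qquad-4\mathsf q_2=V+c_j',$$
with constants $c_j,c'_j=O(m(j))$. Moreover, $|V|\ge cj^{\alpha-1}$ and $V\to\infty$. It follows that
$$16jH(\xi)=\bar\xi^2\big(\alpha m(\bar\xi)+c_j''+\text{small}\big).$$
By Cauchy's estimate and (2.1), in a slightly smaller sector,
$$H(\xi)-H(\xi-j)=a_jW(\xi)+b_j\xi+\xi\cdot\text{small},\qquad a_j=O(1),\quad b_j=O(m(j)).$$

The lower order terms of $\xi\mathsf q_3$ have the same form. Also, $\xi(K-\tilde K)$ is exactly a linear combination of $W(\xi)$ and $\xi$. Subtracting all these multiples of $W(\xi)$ and $\xi$ from $B^{\rm ph}$ leaves a function that is $o(\xi)$. By (3.3) and Lemma 3.2, this function is $B$.

Thus $E_j=O(j^\alpha\log^2j)$ for $\xi\le2C_1j$, and $E_j'=O(j^{\alpha-1}\log^2j)$ beyond that point. The stated bound follows. ∎

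### A.2. The twist matrices

Put $\mathfrak m(x)=c_\alpha\int_1^{|x|}t^{\alpha-2}dt$. By (2.1), $J^{1-\alpha}(m(Jx)-m(J))\to\mathfrak m(x)$. Consequently $J^{-1-\alpha}K(Jx,Jy)$ and $J^{-1-\alpha}\tilde K(Jx,Jy)$ converge, locally uniformly for $x,y>0$, to
$$\mathsf k(x,y)=\int_{-y}^y(y-|t|)\big(\mathfrak m(x+t)-\mathfrak m(t)\big)dt,$$
$$\tilde{\mathsf k}(x,y)=\int_{-y}^y(y-|t|)\big(\mathfrak m(x+t)-\mathfrak m(x)\big)dt .$$
These limits are continuous, and they are analytic for $x\ne y$.

Let $\mathtt j/J\to y$ in the cone $0<y_1<\dots<y_\nu$. By Lemma A.1, the matrices $J^{-3-\alpha}\mathbb A$ and $J^{-3-\alpha}\mathbb A^{\rm ph}$ converge. Up to invertible diagonal factors, their limits are
$$\big(2\tilde{\mathsf k}(y_i,y_n)-1_{i=n}\mathsf k(y_i,y_i)\big)_{i,n}\qquad\text{and}\qquad\big((2-1_{i=n})\,\mathsf k(y_i,y_n)\big)_{i,n}.\tag{A.2}$$

By strict concavity, $\tilde{\mathsf k}(1,1)<0$. Also
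$$\mathsf k(1,1)=4\int_0^1(1-t)\big(\mathfrak m(2t)-\mathfrak m(t)\big)dt>0 .$$
At $y=(1,\dots,1)$ the first matrix in (A.2) is therefore negative definite. The second has eigenvalues $(2\nu-1)\mathsf k(1,1)$ and $-\mathsf k(1,1)$. By continuity and analyticity, both determinants are nonzero almost everywhere in the cone.

### A.3. Exact resonances are rare

The next lemma rests on the classical principle that a curved graph contains few lattice points [J].

**Lemma A.2.** *Fix $l$ with $|l|\ge3$. The number of $\mathtt j\in[1,J]^\nu$ for which*
$$\sum_il_iW(j_i)=W(\xi+\mathtt j\cdot l)-W(\xi)\tag{A.3}$$
*has a solution $\xi\in\mathbb Z$ is $o(J^\nu)$.*

*Proof.* Equation (A.3) is unchanged if we add a linear function to $W$. The functions $J^{1-\alpha}x(m(Jx)-m(J))$ converge to $\mathfrak W(x)=x\,\mathfrak m(x)$, locally uniformly, and in $C^1$ away from zero. So the rescaled equation converges to
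$$G(y,x):=\sum_il_i\mathfrak W(y_i)-\mathfrak W(x+y\cdot l)+\mathfrak W(x)=0 .$$
Fix $i$ with $l_i\ne0$, and write $y',l'$ for the remaining components.

**Step 1: there are no affine branches.** Suppose that $G=0$ on an open set of $y$, for $x=py_i+q(y')$ with $p$ constant. Differentiate twice in $y_i$. The function $\mathfrak W''$ is a nonzero multiple of $\operatorname{sgn}(x)|x|^{\alpha-2}$, and the functions $|y_i-c|^{\alpha-2}$ with distinct $c$ are linearly independent. Hence the singular points of the nonzero terms coincide. There are three cases.

- If $p\ne0$ and $p\ne-l_i$, we get $q=0$ and $l'=0$. Then $l_i\mathfrak W(y_i)=\mathfrak W((p+l_i)y_i)-\mathfrak W(py_i)$. By oddness we may assume that $l_i\ge3$. By convexity, the right side is at least $2\mathfrak W(l_iy_i/2)>l_i\mathfrak W(y_i)$. This is a contradiction.
- If $p=0$, we get $q=-y'\cdot l'$. Then $\mathfrak W(l_iy_i)-l_i\mathfrak W(y_i)$ is constant, so $|l_i|=1$. What remains is the equation $G=0$ for $l'$, with $x=0$. The same argument gives $|l'|\le1$, which contradicts $|l|\ge3$.
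- The case $p=-l_i$ reduces to the previous one by the symmetry $x\mapsto-x-y\cdot l$.

**Step 2: the local branches.** By Step 1 and analyticity, for almost every $y$ we have $y\cdot l\neq0$, and $G(y,x)\ne0$ at the three points $x=0$, $x=-y\cdot l/2$ and $x=-y\cdot l$.

The function $G$ is strictly monotone and unbounded in $|x+y\cdot l/2|$. The right side of (A.3) is monotone in the same way. So near such a point $y$, the equation $G=0$ has at most two branches $x(y)$, and they are simple and analytic. For large $J$, all solutions of (A.3) there lie on graphs $\xi=Jx_J(\mathtt j/J)$, with $x_J\to x$ in $C^1$.

**Step 3: counting.** By Step 1, the analytic function $\partial_{y_i}x$ is not constant. It is therefore irrational almost everywhere.

Fix $R$, and consider a point where $\partial_{y_i}x$ is irrational. In a small neighborhood of it, and for large $J$, none of the numbers $n\,\partial_{y_i}x_J$ with $1\le n\le R$ is close to an integer. Two integer points of the graph that lie over one line in the direction $\mathtt e_i$ are then more than $R$ apart.

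So almost every $y$ has a neighborhood in which the resonant $\mathtt j$ have upper density at most $2/R$. Cover all but an arbitrarily small part of $(0,1]^\nu$ by finitely many disjoint cubes inside such neighborhoods. Then let $R\to\infty$. ∎

### A.4. Proof of Theorem 1.2

Let $\mathcal K$ be a compact subset of $\{0<y_1<\dots<y_\nu\le1\}$ on which both matrices (A.2) are invertible. By Section A.2, it can be chosen with complement of arbitrarily small measure. Let $\mathtt j/J\in\mathcal K$ with $J$ large. Then (H2) holds, and $|\mathbb A^Tl|\ge c_{\mathcal K}J^{3+\alpha}|l|$.

Suppose that (H3) fails for some $l$ and $\xi$. Since $|\xi'-\xi|\le J|l|$, Lemma A.1 and (A.1) give
$$c_{\mathcal K}|l|\le J^{-3-\alpha}|\vec B(\xi')-\vec B(\xi)|\le C+CJ^{-3/2}|l| .$$
Hence $|l|\le C_{\mathcal K}$. Also $|l|\ge3$, because there are no three- or four-wave resonances.

Thus a failure of (H1) or (H3) produces a solution of (A.3) for one of finitely many $l$ with $|l|\ge3$. By Lemma A.2, this happens for $o(J^\nu)$ choices of $\mathtt j$. Letting $\mathcal K$ exhaust the cone up to a null set completes the proof. ∎
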